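\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\BD}{\mathbb D}\newcommand{\BE}{\mathbb E}\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}\newcommand{\BV}{\mathbb V}
\newcommand{\BX}{\mathbb X}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}\newcommand{\CS}{\mathcal S}\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}\newcommand{\CZ}{\mathcal Z}
\newcommand{\sw}{\mathsf w}\newcommand{\bO}{\breve O}
\newcommand{\Ltimes}{\otimes^{\mathbb L}}
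\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\Hor}{Hor}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\U}{U}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\length}{length}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
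\numberwithin{equation}{section}
\begin{document}

\title{A local proof of the Arithmetic Fundamental Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a purely local proof of the arithmetic fundamental lemma over $\BQ_p$ for every odd $p$. It rests on a closed formula for the intersection multiplicity of a Kudla--Rapoport divisor with a CM point, in terms of the Tate module of the point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The formula of Gross and Zagier \cite{GZ} has a conjectural extension to unitary Shimura varieties of any dimension \cite{GGP}. W.~Zhang \cite{Z12} proposed to attack it with a relative trace formula. At the inert places of good reduction this led him to the arithmetic fundamental lemma (AFL),
\[
\partial\Orb(\gamma)=-\Int(g)\cdot\log p,
\]
which equates the derivative of an orbital integral with an intersection number on a Rapoport--Zink space, cf.\ Conjecture \ref{AFL}. In \cite{Z21} he proved it over $\BQ_p$, for odd $p\geq n$ and strongly regular semisimple elements. His proof is global, and he asked there whether a local one exists.

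This paper gives a local proof, cf.\ Theorem \ref{thm AFL}. It covers the group version and the semi-Lie algebra version, for all strongly regular semisimple elements, all $n$ and all odd $p$. The Jacquet--Rallis fundamental lemma (FL) is obtained on the way. We use no Shimura variety, trace formula, Green function or modularity theorem for generating series, and we assume no case of the FL or the AFL.

Let us describe the method. The semi-Lie algebra version concerns the intersection number $\Int(g,u)$ of the derived fixed point locus of $g$ with the special divisor $\CZ(u)$. We fix $g$ and regard both sides as functions of $u$. By induction on $n$, their difference is supported on vectors whose norm is divisible by $p$. A function with such support vanishes if it is an eigenfunction of the Fourier transform with the appropriate sign. We call such eigenfunctions \emph{modular}.

Neither side of the AFL is modular, so we must show that they fail to be modular in the same way. On the analytic side, differentiating a functional equation shows that the derivative is modular up to an explicit function $\Hor(u)$, a sum over self-dual lattices (\S\ref{s:weil}). On the geometric side, the fixed point locus has a vertical part and a horizontal part (\S\ref{s:fix}). The vertical part is modular by a B\'ezout count (\S\ref{s:vert}). The horizontal part consists of points with complex multiplication by an order that is in general not maximal. We prove that it contributes exactly $\Hor(u)$, lattice by lattice (\S\ref{s:CM}).

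This last computation is the main new step. For a $p$-divisible group $X$ of signature $(n-1,1)$, the multiplicity of $\CZ(u)$ is the valuation of a point on a one-dimensional formal group of extensions, which behaves badly under isogenies of $X$. We map $X$ to the $p$-divisible group $X'$ of signature $(n,1)$ with the same Tate module. The formal group attached to $X'$ has finite height, so valuations on it can be computed by passing to a maximal order. The two valuations differ by a constant, and self-duality determines this constant.

Apart from Dieudonn\'e and Grothendieck--Messing theory and the basic geometry of the Rapoport--Zink space, we quote four general results on $p$-divisible groups. They are the classification over $O_C$ \cite{SW}, the existence of groups of a given CM type \cite{CCO}, Raynaud's equations \cite{Ra}, and the isotriviality of isoclinic families \cite{OZ}. Each is stated where it is used.

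We now turn to earlier work. The statement proved here is not new. Mihatsch and W.~Zhang \cite{MZ} extended \cite{Z21} to any $p$-adic field with at least $n$ residue classes, and Z.~Zhang \cite{ZZ} removed this bound. We treat only $\BQ_p$. These proofs are all global. As far as we know, local arguments were available only in special cases, such as $n\leq3$ \cite{Z12}, minuscule elements \cite{RTZ} and maximal orders \cite{Mi}.

Several ideas below are borrowed. The induction and the use of the Weil representation come from \cite{Z21}. Proposition \ref{reduction} is the reduction of \cite[\S4]{Z21}, in the form given by the relative Cayley map of \cite{ZZ}. Our proof of the FL, a theorem of Yun and Gordon \cite{Y} for large $p$, is a variant of the local proof of Beuzart-Plessis \cite{BP}. The plan of separating horizontal and vertical cycles and then applying an uncertainty principle is that of Li and W.~Zhang \cite{LZ} for the Kudla--Rapoport conjecture. Proposition \ref{vertical} is their ``local modularity''; we give a direct proof which avoids the cohomology of Deligne--Lusztig varieties. The multiplicity formula extends those of Gross \cite{Gr} for quasi-canonical liftings and of Howard \cite{Ho12} for maximal orders. Integrals similar to \eqref{integral} occur for Lubin--Tate towers in \cite{YZZ,Li}, and the group of extensions is a variant of the internal Hom of \cite[\S4.1]{CS}.

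\subsection{Notation}
\begin{itemize}
\item $p$ is an odd prime, $F/\BQ_p$ is the unramified quadratic extension, $k=\bar\BF_p$, and $\bO=W(k)\supset O_F$ has fraction field $\breve F$. The field $C$ is a completed algebraic closure of $\breve F$, with valuation $v(p)=1$. The letter $K$ denotes a finite extension of $\breve F$ in $C$.
\item A module over $O_F\otimes\bO$ splits as $M_0\oplus M_1$, where $O_F$ acts on $M_0$ through $O_F\subset\bO$ and on $M_1$ through the conjugate embedding. Homomorphisms of $p$-divisible groups with $O_F$-action are $O_F$-linear.
\item Hermitian forms are linear in the first variable, and $\pair{u,u}$ is the norm of $u$. An $O_F$-lattice $L$ is \emph{integral} if $L\subset L^\vee$, and a \emph{vertex lattice} if $L\subset L^\vee\subset p^{-1}L$.
\item $\psi$ is a character of $\BQ_p$ with kernel $\BZ_p$. For a Schwartz function $\phi\in\CS(V)$ on a hermitian space, $\hat\phi(w)=\int\phi(u)\psi(\tr\pair{u,w})\,du$. Measures on hermitian spaces are self-dual.
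\end{itemize}

\part{Orbital integrals}

\section{AFL and lattice counting}

\subsection{The AFL conjecture}
We follow the conventions of \cite[\S\S2--3]{Z21}. Let $\CE$ be the principally polarized Lubin--Tate $O_F$-module over $\bO$ of signature $(1,0)$, with special fiber $\BE$. Let $\CN=\CN_n$ be the Rapoport--Zink space of principally polarized $p$-divisible groups $X$ with $O_F$-action of signature $(n-1,1)$, framed by a supersingular object $\BX$ over $k$. It is formally smooth over $\bO$ of relative dimension $n-1$, and carries the line bundle $\CL=(\Lie X)_1$.

The space $\BV=\BV_n=\Hom(\BE,\BX)\otimes\BQ$, with the form $\pair{u,u'}=u'^*\circ u$, is the hermitian space of dimension $n$ with no self-dual lattice. The group $\U(\BV)$ acts on $\CN$. Let $\CZ(u)\subset\CN$ be the locus where $u$ lifts to a homomorphism $\CE\to X$. We use two standard facts.
\begin{enumerate}
\item[(N1)] For $u\neq0$, $\CZ(u)$ is a Cartier divisor. If $\pair{u,u}=1$, then $X^\flat\mapsto X^\flat\times\CE$ identifies $\CN_{n-1}$ with $\CZ(u)$ \cite[Prop.\ 3.5, Lem.\ 5.2]{KR}.
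\item[(N2)] For $s\in\CN(k)$, $\Lambda_s=\Hom(\BE,X_s)$ is a vertex lattice. For a vertex lattice $\Lambda$, the points with $\Lambda\subset\Lambda_s$ form a projective variety $\CV(\Lambda)\subset\CN_\red$ (\cite{VW}, \cite[Prop.\ 4.1]{KR}).
\end{enumerate}

Let $V$ be any hermitian space of dimension $n$. A pair $(g,u)\in\U(V)\times V$ is \emph{strongly regular semisimple} (srs) if the characteristic polynomial of $g$ is separable and $u$ is a cyclic vector for $g$. When $V=\BV$, let $\Gamma_g$ and $\Delta$ be the graph of $g$ and the diagonal in $\CN\times\CN$. Put $\CN^g=\Gamma_g\cap\Delta$ and
\[
\Int(g,u)=\chi\bigl(\CN,\ (\CO_{\Gamma_g}\Ltimes\CO_\Delta)\Ltimes\CO_{\CZ(u)}\bigr).
\]
Fix $u_0\in\BV$ of norm one. Then $g$ is called srs if $(g,u_0)$ is, and $\Int(g)$ is the intersection number in $\CZ(u_0)\times\CN$ of the graphs of the inclusion and of $g$.

Let $\gamma\in\GL_n(F)$ satisfy $\gamma\bar\gamma=1$, and let $u_1$ and $u_2$ be a column and a row vector over $\BQ_p$. The triple $(\gamma,u_1,u_2)$ \emph{matches} $(g,u)$ if $\gamma$ and $g$ have the same characteristic polynomial and $u_2\gamma^iu_1=\pair{g^iu,u}$ for all $i$. In that case put $m=v(\det(\gamma^iu_1)_{0\leq i<n})$ and
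\[
\Orb((\gamma,u_1,u_2),s)=(-1)^m\int_{\GL_n(\BQ_p)}\one(h^{-1}\gamma h,\,h^{-1}u_1,\,u_2h)\,(-p^{-s})^{v(\det h)}\,dh.
\]
Here $\one$ is the characteristic function of the integral triples, $\vol\GL_n(\BZ_p)=1$, and $(-1)^m$ is the transfer factor. Let $e$ be the last basis vector and $e^*$ its transpose. We say that $\gamma$ matches $g$ if $(\gamma,e,e^*)$ matches $(g,u_0)$. The integral $\Orb(\gamma,s)$ is given by the same formula for this triple, with $h$ running over $\GL_{n-1}(\BQ_p)$ and $\vol\GL_{n-1}(\BZ_p)=1$. We write $\partial\Orb$ for the derivative at $s=0$.

\begin{conjecture}[AFL for strongly regular semisimple elements]\label{AFL}\hfill
\begin{enumerate}
\item[(a)] \textup{(Group version)} If $n\geq2$ and $\gamma$ matches an srs element $g\in\U(\BV_n)$, then $\partial\Orb(\gamma)=-\Int(g)\log p$.
\item[(b)] \textup{(Semi-Lie algebra version)} If $(\gamma,u_1,u_2)$ matches an srs pair $(g,u)\in\U(\BV_n)\times\BV_n$, then $\partial\Orb(\gamma,u_1,u_2)=-\Int(g,u)\log p$.
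\end{enumerate}
\end{conjecture}

\subsection{Lattices}
Let $u\in V$ be cyclic for $g$. Let $\CM(g,u)$ be the set of $O_F$-lattices $M$ with $gM=M$ and $u\in M\cap M^\vee$. If it is not empty, then $R=O_F[g]$ is an order and $Ru$ is the smallest element of $\CM(g,u)$. The adjoint involution $a\mapsto\bar a$ of $F[g]$ sends $g$ to $g^{-1}$. Define an antiunitary involution of $V$ by $\sigma_u(au)=\bar au$, and put
\[
P(g,u;z)=\sum_{M\in\CM(g,u),\ \sigma_uM=M}z^{\length(M/Ru)},\qquad N(g,u)=\#\{M\in\CM(g,u)\mid M=M^\vee\}.
\]
Both are unchanged when $u$ is multiplied by an element of $R^\times$, so they are locally constant in $u$. If $s\in\CN^g\cap\CZ(u)$, then $\Lambda_s\in\CM(g,u)$. Hence $P$, $N$ and $\Int$ all vanish when $\CM(g,u)$ is empty.

\begin{lemma}\label{translate}
Conjecture \ref{AFL} follows from the identities $P(g,u;-1)=0$ and $P'(g,u;-1)=\Int(g,u)$ for srs pairs in $\BV_n$.
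\end{lemma}

\begin{proof}
The isomorphism $F^n\to V$ given by $\gamma^iu_1\mapsto g^iu$ carries $\gamma$, $u_2$ and the Galois conjugation to $g$, $\pair{\cdot,u}$ and $\sigma_u$. The orbital integral is thus a sum over the $\sigma_u$-stable lattices $M=hO_F^n$ in $\CM(g,u)$, and $v(\det h)=m-\length(M/Ru)$. Therefore
\[
\Orb((\gamma,u_1,u_2),s)=p^{-ms}P(g,u;-p^s),
\]
which gives (b).

A lattice that contains $e$ and on which $e^*$ is integral is the sum of $\BZ_pe$ and a lattice in $\ker e^*$. So $\Orb(\gamma,s)=\Orb((\gamma,e,e^*),s)$. The graph of $g$ in $\CZ(u_0)\times\CN$ is the derived restriction of $\Gamma_g$, so $\Int(g)=\Int(g,u_0)$. Thus (a) is a special case of (b).
\end{proof}

\subsection{Reduction for vectors of unit norm}

\begin{proposition}\label{reduction}
Let $n\geq2$, and let $g\in\U(V)$ have separable characteristic polynomial. For almost every $u$ of unit norm with $\CM(g,u)\neq\emptyset$, there is an srs pair $(g^\flat,b)$ in $V^\flat=u^\perp$ such that
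\[
P(g,u;z)=P(g^\flat,b;z),\qquad N(g,u)=N(g^\flat,b),
\]
and, when $V=\BV_n$, also $V^\flat\simeq\BV_{n-1}$ and $\Int(g,u)=\Int(g^\flat,b)$.
\end{proposition}

\begin{proof}
Scale $u$ by a unit so that $\pair{u,u}=1$. Then $d=\pair{gu,u}$ lies in $O_F$. Replacing $g$ by $-g$ if necessary, we may assume that $1-d$ is a unit. Write
\[
gu=b+du,\qquad g^{-1}u=b'+\bar du,\qquad gy=hy+\pair{y,b'}u\quad(y\in V^\flat),
\]
with $b,b',hy\in V^\flat$. For $y\in V^\flat$ there are unique $\lambda\in F$ and $g^\flat y\in V^\flat$ with $g(y+\lambda u)=g^\flat y+\lambda u$. This description shows that $g^\flat$ is unitary. With the unit $\nu=(1-\bar d)/(1-d)$ one finds
\begin{equation}\label{cayley}
g^\flat=h+(1-d)^{-1}\pair{\cdot,b'}\,b,\qquad g^\flat b'=\nu b.
\end{equation}

If a $g^\flat$-stable subspace contains $b$, then its sum with $Fu$ is $g$-stable. So $b$ is cyclic for $g^\flat$. The discriminant of $g^\flat$ is a rational function of $u$ on the $\BQ_p$-variety $V$. It is not identically zero: over $\bar\BQ_p$ we may take for $u$ an anisotropic eigenvector of $g$ with eigenvalue $\neq1$, and then $g^\flat=g|_{u^\perp}$. The same holds for $-g$. Hence $(g^\flat,b)$ is srs for $u$ outside a hypersurface.

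A lattice with $u\in M\cap M^\vee$ has the form $M^\flat\oplus O_Fu$. It is $g$-stable if and only if $hM^\flat\subset M^\flat$, $b\in M^\flat$ and $b'\in M^{\flat\vee}$. By \eqref{cayley}, this means that $M^\flat\in\CM(g^\flat,b)$. The resulting bijection respects lengths and duality. The involution $\sigma_u$ preserves $V^\flat$, conjugates $g^\flat$ to its inverse and sends $b$ to $b'$. So it acts on $V^\flat$ as $\nu(g^\flat)^{-1}\sigma_b$, and it fixes the same elements of $\CM(g^\flat,b)$ as $\sigma_b$. This proves the assertions on $P$ and $N$.

Now let $V=\BV_n$. By (N1), the intersection of $\Gamma_g$ with $\CZ(u)\times\CZ(u)=\CN_{n-1}\times\CN_{n-1}$ is the locus of $(X_1,X_2)$ where $h\colon X_1\to X_2$, $b\colon\CE\to X_2$ and $b'^*\colon X_1\to\CE$ are homomorphisms. By \eqref{cayley}, this locus is $\Gamma_{g^\flat}\cap(\CN_{n-1}\times\CZ(b))$. It is a Cartier divisor on $\Gamma_{g^\flat}$, so it has codimension $n-1$. The $n-1$ local equations of $\Gamma_g$ therefore remain a regular sequence, and the derived restriction of $\CO_{\Gamma_g}$ is $\CO_{\Gamma_{g^\flat}}\Ltimes\CO_{\CN_{n-1}\times\CZ(b)}$. Restricting to the diagonal gives $\Int(g,u)=\Int(g^\flat,b)$.
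\end{proof}

\section{Weil representation and orbital integrals}\label{s:weil}

\subsection{Setup}\label{ss:setup}
From now on we fix the characteristic polynomial of $g$, and assume that it is separable with coefficients in $O_F$. Let $E=F[g]\supset R=O_F[g]$, and let $E_0\supset R_0$ be the subrings fixed by the involution. We write $\tr$ and $\Nm$ for the trace and norm of $E_0/\BQ_p$. Decompose $E_0=\prod_iE_{0,i}$ into fields. Let $\ord_i$, $\pi_i$, $\mathfrak d_i$, $e_i$ and $q_i=p^{f_i}$ be the normalized valuation, a uniformizer, the different, the ramification index and the residue cardinality of $E_{0,i}$. We call $i$ \emph{inert} if $E_i=E_{0,i}\otimes F$ is a field.

A \emph{$g$-space} is a hermitian space $V$ with a unitary operator $g$ having the given characteristic polynomial. It is free of rank one over $E$. Define $\xi\colon V\to E_0$ by
\[
\pair{bu,u}=\tr(b\,\xi(u)),\qquad b\in E_0.
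\]
The cyclic vectors map onto a coset $\Omega_V$ of the norms from $E^\times$ in $E_0^\times$. The fibers are the orbits of $E^1=\{a\in E\mid a\bar a=1\}$, and each coset comes from exactly one $g$-space. We identify $E^1$-invariant functions on the cyclic vectors with functions on $\Omega_V$, extended by zero to $E_0$. Letting $V$ vary, we view $P$ and $N$ as functions on $E_0$.

Fix a discrete, cocompact, torsion-free subgroup $\Gamma\subset E^1$. It acts freely on the $g$-stable vertex lattices of $V$, with finitely many orbits. Indeed, if $p^rO_E\subset R$, then $p^rO_E\Lambda\subset\Lambda\subset O_E\Lambda$. So $O_E\Lambda$ is at bounded distance from its dual, and such $O_E$-lattices are finite in number modulo $E^1$.

\subsection{Modular functions}
For $\varphi\in L^2(E_0)$ let $\check\varphi(b)=\int\varphi(\xi)\psi(\tr b\xi)\,d\xi$, with the self-dual measure. Put $J(b)=(-p)^{v(\Nm b)}$. The formula
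\[
(\sw\varphi)\check{\ }(b)=J(b)\,\check\varphi(-b^{-1})
\]
defines a unitary involution $\sw$ of $L^2(E_0)$.

\begin{definition}
A function $\varphi\in L^2(E_0)$ is \emph{modular} if $\sw\varphi=\varphi$. A function $\phi\in\CS(V)$ is \emph{good} if $\phi$ and $\hat\phi$ are supported on vectors with norm in $\BZ_p$.
\end{definition}

\begin{lemma}\label{modular}
Let $V$ be a $g$-space.
\begin{enumerate}
\item[(a)] If $\varphi$ is modular, so is $\one_{\Omega_V}\varphi$.
\item[(b)] If $\phi\in\CS(V)$ is good and $u\mapsto\sum_{\gamma\in\Gamma}\phi(\gamma u)$ is $E^1$-invariant, then this sum is modular.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\phi\in\CS(V)$, let $\phi_*\,d\xi$ be the push-forward of $\phi\,du$ under $\xi$. Then $\phi_*(\xi(u))=\int_{E^1}\phi(au)\,da$ for a Haar measure $da$. This function has bounded support and grows at most polynomially in the $\ord_i\xi$, so it lies in $L^2$. Its Fourier transform is $b\mapsto\int\phi(u)\psi(\pair{bu,u})\,du$. The form $\pair{b\,\cdot,\cdot}$ has Weil index $\pm(-1)^{v(\Nm b)}$, with a sign depending only on $V$. So Weil's formula for the Fourier transform of a quadratic character \cite{We} reads
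\[
\sw\phi_*=\pm(\hat\phi)_*.
\]
The functions $\phi_*$ are dense in $L^2(\Omega_V)$. Hence $\sw$ preserves each summand of $L^2(E_0)=\bigoplus_VL^2(\Omega_V)$, which proves (a).

In (b) the sum is a constant multiple of $\phi_*$. Since $\phi$ is good, the Fourier transforms $\theta$ of $\phi_*$ and $\theta'$ of $\sw\phi_*$ are both $\BZ_p$-periodic. Therefore
\[
\theta'(b)=\theta'(b+1)=J(b+1)\,\theta\Bigl(1-\frac1{b+1}\Bigr)=J(b)\,\theta'\Bigl(-1-\frac1b\Bigr)=J(b)\,\theta'\Bigl(-\frac1b\Bigr)=\theta(b).\qedhere
\]
\end{proof}

\begin{lemma}[Uncertainty principle]\label{uncertainty}
Let $\varphi$ be modular with bounded support. If $\varphi$ vanishes almost everywhere outside $\{\tr\xi\in p\BZ_p\}$, then $\varphi=0$.
\end{lemma}

\begin{proof}
The function $\check\varphi$ is continuous, bounded and $p^{-1}\BZ_p$-periodic. Let $b\in E_0$. The monic polynomial $\Nm(pb+x)$ has $n$-th finite difference $n!$, and $v(n!)<n$. So $v(\Nm(pb+x))<n$ for some integer $x$. Then $b'=b+x/p$ satisfies $|J(b')|\leq p^{-1}$, and
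\[
|\check\varphi(b)|=|\check\varphi(b')|=|J(b')\,\check\varphi(-1/b')|\leq p^{-1}\sup|\check\varphi|.\qedhere
\]
\end{proof}

\subsection{The value and the derivative}
Write $\varphi=P(\,\cdot\,;-1)$ and $\varphi'=P'(\,\cdot\,;-1)$, as functions on $E_0$. Let $\mathsf A_{i,j}$ be the operator that averages a function over translations by $\pi_i^j\mathfrak d_i^{-1}\subset E_{0,i}$.

\begin{proposition}\label{analytic}
The functions $\varphi$ and $\ \varphi'-\sum_if_i\sum_{j\geq0}(\mathsf A_{i,j}\varphi-\varphi)\ $ are modular.
\end{proposition}

\begin{proof}
For an $R_0$-lattice $M\subset E_0$, let $M^*$ be its dual under the trace form, and define $\ell(M)$ by $\vol M=p^{\ell(M)}\vol R_0$. Identify $V$ with $E$ by means of $u$. Galois descent gives
\[
\varphi_z:=P(\,\cdot\,;z)=\sum_{M\ni1}z^{\ell(M)}\one_{M^*},\qquad\check\varphi_z(b)=\sum_{M\ni1,\,b}z^{\ell(M)}\vol(M)^{-1}.
\]
Each $M$ lies within bounded distance of the fractional ideal $O_{E_0}M$. So the number of $M\ni1$ with $\ell(M)=\ell$ grows polynomially in $\ell$, and both series converge in $L^2$ for $|z|<\sqrt p$. The substitution $M\mapsto bM$ yields
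\[
\check\varphi_z(b)=(-z)^{-v(\Nm b)}J(b)\,\check\varphi_z(-b^{-1}).
\]
Taking $z=-1$ shows that $\varphi$ is modular. Differentiating there gives
\[
(\varphi'-\sw\varphi')\check{\ }(b)=v(\Nm b)\,\check\varphi(b)=\bigl(\mu(b)-\mu(b^{-1})\bigr)\check\varphi(b),\qquad\mu(b):=\sum_if_i\min(0,\ord_ib).
\]
On $M\subset p^{-\ell(M)}R_0$ we have $|\mu|\leq n\ell(M)$, so $\mu\check\varphi\in L^2$. Hence $\check\varphi'-\mu\check\varphi$ is the Fourier transform of a modular function. Finally, $\min(0,\ord_ib)=\sum_{j\geq0}(\one_{\ord_ib\geq-j}-1)$, and multiplication by $\one_{\ord_ib\geq-j}$ is the Fourier transform of $\mathsf A_{i,j}$.
\end{proof}

Let $i$ be inert. For $t$ in a hermitian line over $E_i$, let $\ord t$ be the integer such that $\xi(t)$ generates $\pi_i^{\ord t}\mathfrak d_i^{-1}$. Its parity is constant and classifies the line. The lattice $\{\ord\geq j\}$ has dual $\{\ord\geq-1-j\}$. It has volume $q_i^{-j}$ if $j$ has the parity of the line.

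Now let $g\in\U(\BV)$. Write $\BV=\BV_i\oplus\BV^i$ with $\BV_i=E_i\BV$, and accordingly $u=u_i+u^i$. Let $V_i$ be the hermitian $E_i$-line whose parity is opposite to that of $\BV_i$. For a lattice $T\subset V_i\oplus\BV^i$ put
\begin{equation}\label{def h}
h_T(u)=\frac1{q_i+1}\sum_{0\leq j\leq\ord u_i}q_i^{j+1}\vol\{t\in V_i\mid\ord t\geq j,\ t+u^i\in T\}.
\end{equation}
Define
\[
\Hor(u)=\sum_{i\text{ inert}}f_i\sum_Th_T(u),
\]
where $T$ runs over the $g$-stable self-dual lattices in $V_i\oplus\BV^i$. These lattices form finitely many $\Gamma$-orbits. So on cyclic vectors the sum is locally finite, locally constant and $E^1$-invariant.

\begin{corollary}\label{derivative}
Assume that $\varphi=N$ on $E_0^\times$. Then $\one_{\Omega_\BV}\varphi'-\Hor$ is modular.
\end{corollary}

\begin{proof}
We restrict the second function of Proposition \ref{analytic} to $\Omega_\BV$, using Lemma \ref{modular}(a). On $\Omega_\BV$ we have $\varphi=N=0$. A translation in $E_{0,i}$ moves $\xi(u)$ out of $\Omega_\BV$ only if $i$ is inert and the parity of the $i$-th component changes. So $\mathsf A_{i,j}\varphi$ vanishes at $\xi(u)$ unless $i$ is inert and $\ord u_i\geq j$.

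In that case it is the average over $\pi_i^j\mathfrak d_i^{-1}$ of the function that equals $\sum_T\one_T(t+u^i)$ at $\xi(t)$, for $t\in V_i$, and vanishes elsewhere. Give $E_{0,i}$ the Haar measure with $\vol\mathfrak d_i^{-1}=1$. Comparing the volumes of the sets $\{\ord t=r\}$ and of their images shows that $\xi$ carries $dt$ to $1+q_i^{-1}$ times this measure on $\xi(V_i)$. So the average is the sum over $T$ of the $j$-th term of \eqref{def h}.
\end{proof}

\part{Intersection numbers}

\section{Local intersection: vertical cycles}\label{s:vert}

\subsection{Dieudonn\'e modules}\label{ss:dieu}
In this subsection and its applications, scalars are extended from $O_F$ along the conjugate embedding. The covariant Dieudonn\'e module $\BD(\BE)$ has a basis $\epsilon_0,\epsilon_1$ with $\mathsf F\epsilon_0=\mathsf V\epsilon_0=\epsilon_1$. The map $u\mapsto u(\epsilon_1)$ identifies $\BV\otimes\breve F$ with $\BD(\BX)_1[1/p]$. Under it, $\tau=\mathsf F\mathsf V^{-1}$ is the $p^2$-Frobenius on the coefficients.

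For $s\in\CN(k)$ put $A_s=\mathsf V\BD(X_s)_0$ and $B_s=\BD(X_s)_1$. Then $A_s$ and $\tau A_s$ have colength one in $B_s$, and $B_s/A_s=\CL_s$. A vector $u$ is a homomorphism $\BE\to X_s$ if and only if its adjoint $X_s\to\BE$ is one. This gives two descriptions of $\Lambda_s$:
\begin{equation}\label{lattice}
\Lambda_s=\BV\cap A_s=\{w\in\BV\mid\pair{B_s,w}\subset\bO\}.
\end{equation}
If $\Lambda\subset\Lambda_s$ is a vertex lattice, then $A_s$ and $B_s$ lie between $\Lambda\otimes\bO$ and $\Lambda^\vee\otimes\bO$. So they define subspaces $\bar A_s\subset\bar B_s$ of $\bar\Lambda\otimes k$, where $\bar\Lambda=\Lambda^\vee/\Lambda$. Every $\BF_{p^2}$-linear form on $\bar\Lambda$ is of the shape $\lambda_w=p\pair{\cdot,w}\bmod p$ with $w\in\Lambda^\vee$. By \eqref{lattice},
\begin{equation}\label{nonvanishing}
\lambda_w(\bar B_s)=0\iff w\in\Lambda_s.
\end{equation}

The Hodge filtration of $\CE$ is $\BD(\CE)_1$. By Grothendieck--Messing theory \cite{Me}, a homomorphism $u\colon\CE\to X$ lifts along a square-zero thickening if and only if $u(\epsilon_1)$ maps to zero in $\CL$. Apply this to the first infinitesimal neighborhood of $\CZ(u)$. We obtain a surjection from $\CL^{-1}$ onto the conormal bundle of $\CZ(u)$, and hence, as in \cite{Ho19},
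\begin{equation}\label{normal}
\CO(\CZ(u))|_{\CZ(u)}\simeq\CL|_{\CZ(u)}.
\end{equation}

\subsection{Local modularity}

\begin{proposition}\label{vertical}
Let $\CF$ be a coherent sheaf on a projective variety $Y\subset\CN_\red$. Then $u\mapsto\chi(\CF\Ltimes\CO_{\CZ(u)})$, defined for $u\neq0$, extends to a good function in $\CS(\BV)$.
\end{proposition}

\begin{proof}
\emph{Reduction to curves.} Let $z_u$ and $l$ be the first Chern classes of $\CO(\CZ(u))$ and $\CL$, acting on the Chow groups of $Y$. By \eqref{normal}, $z_u^2=z_ul$. The Riemann--Roch theorem \cite[Cor.\ 18.3.1]{Fu} gives
\[
\chi(\CF)-\chi\bigl(\CF(-\CZ(u))\bigr)=\int_Y(1-e^{-z_u})\cap\mathrm{Td}(\CF)=\int_Yz_u\cap\Bigl(\frac{1-e^{-l}}{l}\cap\mathrm{Td}(\CF)\Bigr).
\]
Only the one-dimensional part of the class in parentheses contributes, and it does not depend on $u$. So it suffices to treat $\phi(u)=\deg\CO(\CZ(u))|_S$, where $S$ is a smooth connected projective curve mapping to $\CN_\red$.

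\emph{The function $\phi$.} Let $\Lambda=\bigcap_{s\in S}\Lambda_s$, a lattice because $S$ is quasi-compact. Each $\Lambda_s$ lies in $\Lambda^\vee$, and each nonzero class in $\Lambda^\vee/\Lambda$ lifts at only finitely many points. So $\Lambda=\Lambda_s$ for almost all $s$, and $\Lambda$ is a vertex lattice. The function $\phi$ vanishes outside $\bigcup_s\Lambda_s$, a set of vectors of integral norm.

The adjoints of the elements of $\Lambda$ define an isogeny $X\to\Lambda^\vee\otimes\BE$ over $S$. It induces a map $\BD(X)_1\to\bar\Lambda\otimes\CO_S$ of vector bundles. Let $\CB$ be its image, and let $\CA$ be the image of the Hodge filtration. On the fibers at $s$, the images are $\bar B_s$ and $\bar A_s$. Their dimensions $d+1$ and $d$ are constant, since the height of the isogeny is. So $\CA\subset\CB$ are subbundles, with $\tau\CA\subset\CB$ and $\CB/\CA=\CL$.

For $u\in\Lambda^\vee$ with class $\bar u\in\bar\Lambda$, let $S_{\bar u}\subset S$ be the closed subscheme where $\bar u\in\CA$. It has the same points as $S\times_\CN\CZ(u)$, by \eqref{lattice}. It also has the same multiplicities, since at each infinitesimal step the obstruction to lifting $u$ is the class of $\bar u$ in $\CB/\CA$. Together with \eqref{normal}, this shows that $\phi$ comes from the following function on $\bar\Lambda$:
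\[
\phi(0)=\deg\CB/\CA,\qquad\phi(\bar u)=\length S_{\bar u}\quad(\bar u\neq0).
\]
In particular $\phi\in\CS(\BV)$, and $\hat\phi$ is supported on $\Lambda^\vee$.

\emph{The Fourier transform.} Let $w\in\Lambda^\vee$ have non-integral norm. We must show that $\hat\phi(w)=0$. By \eqref{nonvanishing}, $\lambda=\lambda_w\colon\CB\to\CO_S$ is surjective. Let $\CB'$ be its kernel. On the bundle $\BP$ of lines in $\CA\oplus\CO_S$, with coordinates $(x:y)$, consider the section
\[
\theta=\tau x-y^{p^2-1}x\quad\text{of}\quad\CB(p^2).
\]
It has no zero with $y=0$, and on $y=1$ it vanishes where $x\in\bar\Lambda$. So its zero scheme is $\coprod_{\bar u}S_{\bar u}$. The component $S_0=S$ has excess bundle $\CB/\CA$, and the other zeros are isolated. By the excess intersection formula \cite[\S\S6.3, 14.1]{Fu},
\[
\sum_{\bar u}\phi(\bar u)=\deg c_{d+1}(\CB(p^2))=p^2\deg\bigl(c_1(\CO(1))\,c_d(\CB'(p^2))\bigr).
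\]
For $a\in\BF_{p^2}^\times$, the equation $\lambda(x)=ay$ defines a smooth divisor of class $\CO(1)$. On it $\lambda(\theta)=0$, so $\theta$ is a section of $\CB'(p^2)$, with zero scheme $\coprod_{\lambda(\bar u)=a}S_{\bar u}$. Hence
\[
\sum_{\lambda(\bar u)=a}\phi(\bar u)=p^{-2}\sum_{\bar u}\phi(\bar u).
\]
By subtraction this holds for $a=0$ as well. Since $\psi(\tr\pair{u,w})$ is a nontrivial character of $\lambda(\bar u)$, we get $\hat\phi(w)=0$.
\end{proof}

\section{Local intersection: CM points}\label{s:CM}

Let $X$ be a $p$-divisible group with $O_F$-action over $O_C$. A quasi-homomorphism $u\colon\CE\to X$ over $O_C/p$ extends uniquely to every $O_C/p^r$. Put
\[
m_X(u)=\sup\{v(a)\mid u\text{ is a homomorphism over }O_C/a\}\in[0,\infty].
\]
If $X$ comes from $x\in\CN(O_C)$, then $m_x(u):=m_X(u)$ is the valuation at $x$ of a local equation of $\CZ(u)$. The aim of this section is the following theorem.

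\begin{theorem}\label{horizontal}
Let $g\in\U(\BV)$ be as in \S\ref{ss:setup}. For every cyclic $u$ we have $\sum_{x\in\CN^g(O_C)}m_x(u)=\Hor(u)$.
\end{theorem}

We use the classification of Scholze and Weinstein \cite[Th.\ B, Th.\ 5.2.1]{SW}.
\begin{enumerate}
\item[(SW)] The functor $X\mapsto(T_pX,\ \Lie X\otimes C\subset T_pX\otimes C(-1))$ is an equivalence, compatible with duality, from $p$-divisible groups over $O_C$ to pairs of a finite free $\BZ_p$-module and such a subspace.
\end{enumerate}
We call $T=\Hom_{O_F}(T_p\CE,T_pX)$ the \emph{Tate lattice} of $X$, and put $V=T\otimes\BQ$.

\subsection{The group of extensions}
Assume that $\CL=(\Lie X)_1$ has rank one. For an $O_C$-algebra $\CR$ in which $p$ is nilpotent, put
\[
\CG_X(\CR)=\varinjlim_r\Hom(\CE_\CR[p^r],X_\CR[p^r]),
\]
with transition maps induced by $p\colon\CE[p^{r+1}]\to\CE[p^r]$. If $X$ is defined over $O_K$, so is $\CG_X$. A quasi-homomorphism $u$ over $\CR$ gives the element $\delta(u)=(p^ru)|_{\CE[p^r]}$, for $r$ large. It vanishes exactly when $u$ is a homomorphism.

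By push-out along $\CE[p^r]\to X$, the group $\CG_X(\CR)$ classifies extensions $\tilde X$ of $\CE$ by $X$ with a splitting up to isogeny. Let $I\subset\CR$ be an ideal with $I^2=0$. Splittings up to isogeny lift uniquely from $\CR/I$ to $\CR$. By Grothendieck--Messing theory, lifting $\tilde X$ amounts to lifting the map $\Fil\CE\to\BD(\tilde X)/\Fil X$ given by its Hodge filtration, compatibly with the projection to $\BD(\CE)$. The lifts form a torsor under $\Hom_{O_F}(\Fil\CE,\Lie X\otimes I)$. After trivializing $\Fil\CE$, we get an exact sequence, functorial in $X$ and $(\CR,I)$,
\begin{equation}\label{smooth}
0\longrightarrow\CL\otimes I\longrightarrow\CG_X(\CR)\longrightarrow\CG_X(\CR/I)\longrightarrow0.
\end{equation}
Let $\hat\CG_X\subset\CG_X$ consist of the sections that vanish modulo a nilpotent ideal. Lifting a generator of $\CL$ successively to the rings $(O_C/p^r)[z]/z^r$ gives a map from the formal affine line to $\hat\CG_X$. It is an isomorphism by \eqref{smooth} and induction on the order of nilpotence. So $\hat\CG_X$ is a one-dimensional formal group with Lie algebra $\CL$.

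Put $\CG_X(O_C)=\varprojlim_r\CG_X(O_C/p^r)$. For $\zeta$ in this group, let $v(\zeta)$ be the supremum of the $v(a)$ such that $\zeta$ vanishes modulo $a$. Thus $m_X(u)=v(\delta(u))$. The subgroup $\{v>0\}$ is the kernel of reduction to $k$. It equals $\hat\CG_X(O_C)$, and on it $v$ is the valuation of the coordinate $z$. The torsion subgroup of $\CG_X(O_C)$ is $\varinjlim\Hom_{O_C}(\CE[p^r],X[p^r])$, which embeds in $V/T$.

\begin{lemma}\label{weierstrass}
Let $\beta\colon X\to X'$ be a homomorphism of such groups that is bijective on $V$ and nonzero on $\CL$. The kernel $\CK$ of $\beta$ on $\CG_X(O_C)$ is a subgroup of $T'/T$. There is $a\in O_C$, of valuation $c$ say, such that $\beta$ kills $\hat\CG_X$ over $O_C/a$ and
\[
\max\bigl(0,\ v(\beta\zeta)-c\bigr)=\sum_{t\in\CK}v(\zeta-t)\qquad\text{for all }\zeta\in\CG_X(O_C).
\]
If $\CK=0$, then $c$ is the valuation of $\beta$ on $\CL$.
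\end{lemma}

\begin{proof}
On $\hat\CG_X$ the map $\beta$ is a power series with nonzero derivative at $0$. Its zeros are simple, because it is a homomorphism. The group $\CG_X(k)$ is torsion, so for every $\zeta$ the points $p^r\zeta$ eventually lie in $\hat\CG_X(O_C)$, where they tend to $0$. As $0$ is an isolated zero of $\beta$, the group $\CK$ is torsion. Hence $\CK\subset T'/T$, and $\CK$ is finite.

The Newton polygon of $\beta$ therefore has finitely many negative slopes. By Weierstrass preparation,
\[
\beta(z)=a\cdot(\text{unit})\cdot\prod_{t\in\CK\cap\hat\CG_X(O_C)}(z-z(t)).
\]
So $\beta$ maps $\hat\CG_X(O_C)$ onto $\{v>c\}$, and the formula holds on $\hat\CG_X(O_C)$. It then holds on $\hat\CG_X(O_C)+\CK$. This set is the whole preimage of $\{v>c\}$, and outside it both sides vanish.
\end{proof}

\subsection{Enlarging the Lie algebra}
Let $X$ have signature $(n-1,1)$. Enlarge the subspace $(\Lie X)_0\otimes C$ to all of $(T_pX\otimes C(-1))_0$, and leave $\CL\otimes C$ unchanged. By (SW) this defines a group $X'$ of signature $(n,1)$ and a homomorphism $\alpha\colon X\to X'$ that is the identity on Tate modules. We write $m_{X'}(u)$ for $m_{X'}(\alpha u)$.

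\begin{proposition}\label{shift}
Let $x\in\CN(O_C)$ reduce to $s\in\CN(k)$, and assume that $X$ with its $O_F$-action is defined over some $O_K$. Let $c$ be the valuation of $\alpha$ on $\CL$, and let $\Lambda=\Lambda_s$. Then
\begin{enumerate}
\item[(a)] $m_x=\max(0,\ m_{X'}-c)$ on $\BV$, and in particular $\Lambda=\{m_{X'}>c\}$;
\item[(b)] $m_{X'}=c$ on $\Lambda^\vee\setminus\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is Lemma \ref{weierstrass}, in which $\CK=0$. For (b) we may assume $c>0$. Let $a$ be as in that lemma, and let $u\in\Lambda^\vee$. We must show that $\alpha\delta(u)$ vanishes over $O_C/a$. Let $\CH$ be the affine algebraic group $\mathcal Hom(\BE[p],X_s[p])$ over $k$. Since $pu\in\Lambda$, we have $\delta(u)\in\CH(k)$.

\emph{Step 1: $\delta(u)$ lies in the identity component of $\CH$.} Let $b_0,\dots,b_d$ be a basis of $\bar B_s$. Let $k'$ be an algebraic closure of the rational function field $k_0=k(t_0,\dots,t_d)$. By Dieudonn\'e theory, a point of $\CH(k')$ is given by the image of $\epsilon_0$, subject to the relation $\mathsf F=\mathsf V$. Applying $p^{-1}\mathsf V$ to this image, we find
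\[
\CH(k')=\{y\in p^{-1}A/A\mid\tau y-y\in B\},
\]
where $A$ and $B$ are the base changes of $A_s$ and $B_s$ to $W(k')$. Here $\delta(u)$ is the class of $u$.

Put $b=\sum t_rb_r$. The solutions $y\in\bar\Lambda\otimes k'$ of $\tau y-y=b$ give points of $\CH(k')$. They form a torsor under $\bar\Lambda$, on which $\Aut(k'/k_0)$ acts by a group of translations. Suppose that this group is smaller than $\bar\Lambda$. Then it is killed by $\tr_{\BF_{p^2}/\BF_p}\circ\lambda$ for some linear form $\lambda\neq0$. So $\nu=\lambda(y)+\lambda(y)^p$ lies in $k_0$, and $\nu^p-\nu=\lambda(b)$. By \eqref{nonvanishing}, $\lambda(b)$ is a nonzero linear form in the $t_r$. This is impossible, since the degree of $\nu^p-\nu$ is divisible by $p$ if it is positive. Hence $y$ and $y+\delta(u)$ are conjugate under $\Aut(k'/k)$, and so lie in the same component of $\CH$.

\emph{Step 2: vanishing on the identity component.} Enlarge $K$ so that we may take $a\in O_K$. Lift the smooth connected affine variety $\CH^\circ_\red$ to a smooth affine scheme $\Spec\CR$ over $O_K/a$. By \eqref{smooth}, the inclusion $\CH^\circ_\red\to\CG_X$ lifts to some $\zeta\in\CG_X(\CR)$. Let $\mathfrak n\subset\CR$ be the maximal ideal of the origin. Modulo $\mathfrak n^r$ the point $\zeta$ lies in $\hat\CG_X$. So $\alpha\zeta$ vanishes over $(\CR/\mathfrak n^r)\otimes O_C/a$ for every $r$.

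Since $\CR$ is flat with integral special fiber, Krull's theorem gives $\bigcap\mathfrak n^r=0$. Since $O_C/a$ is free over $O_K/a$, it follows that $\alpha\zeta=0$. Now evaluate $\zeta$ at an $O_K/a$-point lifting $\delta(u)\in\CH^\circ(k)$. The result differs from $\delta(u)$ by a point of $\hat\CG_X$, which $\alpha$ also kills over $O_C/a$.
\end{proof}

\subsection{The CM points}\label{ss:CM}
Let $x\in\CN^g(O_C)$. Then $R$ acts on $X$, and $V_pX$ is free of rank one over $E$. So $E$ acts on $\Lie X\otimes C$ through a set $\Phi$ of distinct homomorphisms $E\to C$. The polarization shows that $\Hom(E,C)=\Phi\sqcup\bar\Phi$. By the signature condition, the character $\iota$ of $\CL$ is the only element of $\Phi$ that is not $F$-linear. Therefore
\begin{equation}\label{type}
\Phi=\{\iota\}\cup\bigl(\Hom_F(E,C)\setminus\{\bar\iota\}\bigr).
\end{equation}
As $X_k$ is isoclinic of slope $1/2$, the set $\Phi$ contains half of the embeddings of each field factor of $E$. So $\iota$ and $\bar\iota$ factor through the same field, which must be $E_i$ for an inert $i$. We call $\iota$ the \emph{type} of $x$. Each inert $i$ gives $[E_i:F]=e_if_i$ possible types.

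Fix such a type $\iota$, and write $e,q,\pi$ for $e_i,q_i,\pi_i$. Every set of embeddings $E_i\to C$ is the CM type of a $p$-divisible group of height $[E_i:\BQ_p]$ with $O_{E_i}$-action over some $O_K$ \cite[\S3.7]{CCO}. Let $Y$ be such a group for the set $\Phi\cap\Hom(E_i,C)$. Its special fiber is isoclinic of slope $1/2$, so $\Hom(\BE,Y_k)\otimes\BQ$ is an $E_i$-line. By (SW), the quasi-polarizations of $Y$ over $O_C$ that induce the involution of $E_i$ form a torsor under $E_{0,i}^\times$. We choose one for which this line is isometric to $\BV_i$. Then
\[
X^\circ=Y\times(\BV^i\otimes_F\CE)
\]
is a polarized $p$-divisible group up to isogeny, with an action of $E$ and an $E$-linear framing over $O_C/p$.

The framing respects the polarizations over $O_C/p$, because it does so over $k$ and every endomorphism of $\BE$ over $O_C/p$ is constant. Indeed, in a suitable coordinate $[p](z)=z^{p^2}$, and a power series commuting with this has coefficients in $\BF_{p^2}$.

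The rational Tate lattice of $X^\circ$ is a hermitian space $V=V_i\oplus\BV^i$, where $V_i$ is an $E_i$-line. Lemma \ref{maximal} will show that this is the line $V_i$ of \S\ref{s:weil}. For an $O_F$-lattice $T\subset V$, let $X_T$ be the group in the isogeny class of $X^\circ$ with Tate lattice $T$. It is defined over some $O_K$.

\begin{lemma}\label{points}
The map $T\mapsto X_T$ is a bijection from the $g$-stable self-dual lattices in $V$ to the points of $\CN^g(O_C)$ of type $\iota$.
\end{lemma}

\begin{proof}
Let $x$ have type $\iota$. By \eqref{type} and (SW), the $E$-linear quasi-isogenies $X\to X^\circ$ form a torsor under $E^\times$. So do those over $O_C/p$, since the endomorphisms of $\BX$ over $O_C/p$ are constant. Hence exactly one of them is compatible with the framings, and by rigidity it respects the polarizations. Thus $X=X_T$ for a unique lattice $T$. By (SW), the polarization of $X_T$ is principal if and only if $T$ is self-dual, and $g$ acts on $X_T$ if and only if $gT=T$.
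\end{proof}

\subsection{The multiplicity formula}
By (SW), every $t\in V$ is a quasi-homomorphism $\CE\to X'_T$ over $O_C$. So $m_T:=m_{X'_T}$ is defined on $\BV_i\oplus V_i\oplus\BV^i$, and the torsion subgroup of $\CG_{X'_T}(O_C)$ is all of $V/T$. The special fiber of $Y'$ is isoclinic of slope different from $1/2$. So the elements of $\BV_i\oplus V_i$ vanish over $k$, and $\delta$ maps them into $\hat\CG_{X'_T}(O_C)$.

In particular $\hat\CG_{X'_T}(O_C)$ contains the nonzero divisible group $\delta(V_i)$. If the power series $[p^r]$ were divisible by a non-unit $a$, a point of this group would have valuation at least $jv(a)$ for every $j$. This is absurd. Since every isogeny divides a power of $p$, the constant $c$ of Lemma \ref{weierstrass} vanishes for isogenies between the groups $X'_T$. We obtain the distribution relation
\begin{equation}\label{distribution}
m_{T_2}(y)=\sum_{t\in T_2/T_1}m_{T_1}(y-t)\qquad(T_1\subset T_2).
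\end{equation}
The same applies to $Y'$ and lattices in $V_i$. Put
\[
\kappa=\frac{q^2}{e(q^2-1)}.
\]

\begin{lemma}\label{maximal}
The lines $V_i$ and $\BV_i$ have opposite parities. Let $r$ have the parity of $V_i$, and let $L=\{\ord\geq r\}\subset V_i$. If $u\in\BV_i$ satisfies $\ord u<r$, then
\[
m_L(u-t)=\kappa\,q^{\min(\ord u,\,\ord t)-r}\qquad\text{for all }t\in V_i.
\]
\end{lemma}

\begin{proof}
Scaling the polarization of $Y$ by $E_{0,i}^\times$ shifts $\ord$ equally on $V_i$ and $\BV_i$. So we may assume $r=0$. Then $Y=Y_L$ is principally polarized and defines a point of $\CN_{[E_i:F]}$, to which Proposition \ref{shift} applies.

We first compute its constant $c$. Let $\BF=O_{E_i}/\pi$, a field with $q^2$ elements. By Raynaud \cite[Cor.\ 1.5.1]{Ra}, a finite flat group scheme of order $q^2$ over $O_C$ with an action of $\BF$ has coordinate ring
\[
O_C[x_\chi]_\chi\big/(x_\chi^p-d_{\chi^p}\,x_{\chi^p})_\chi.
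\]
Here $\chi$ runs over the embeddings $\BF\to k$, and $x_\chi$ generates the part of the augmentation ideal on which $\BF^\times$ acts by the Teichm\"uller lift of $\chi$. Apply this to $Y[\pi]$ and $Y'[\pi]$. The $\chi$-part of the cotangent space of $Y[\pi]$ is $O_C/d_\chi$. It is also the cokernel of $\pi$ on the $\chi$-part of $(\Lie Y)^\vee$. So $e\,v(d_\chi)$ is the number of elements of the CM type that induce $\chi$.

Let $\iota$ induce $\chi_0$, so that $\bar\iota$ induces $\chi_1=\chi_0^q$. The CM type of $Y'$ is that of $Y$ together with $\bar\iota$. Hence $v(d'_\chi)-v(d_\chi)$ is $1/e$ for $\chi=\chi_1$, and $0$ otherwise. Write $\alpha^*x'_\chi=a_\chi x_\chi$, where $a_\chi\neq0$. Then $a_\chi^pd_{\chi^p}=d'_{\chi^p}a_{\chi^p}$. Going once around the cycle of embeddings gives
\[
v(a_{\chi_1})=q^2v(a_{\chi_1})-1/e,\qquad v(a_{\chi_0})=q\,v(a_{\chi_1})=\kappa/q.
\]
The $\chi_0$-part of the cotangent space is $\CL^\vee/\pi$, and $\kappa/q<1/e$. So $c=\kappa/q$.

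Next, Lemma \ref{weierstrass} gives $v(\pi\zeta)=\sum_{t\in\pi^{-1}L/L}v(\zeta-t)$ on $\CG_{Y'}(O_C)$. Letting $\zeta$ tend to $0$, we see that the valuations of the $q^2-1$ nonzero points $t$ add up to $1/e$. These points are permuted transitively by $O_{E_i}^\times$, so each has valuation $\kappa q^{-2}$. It follows that
\begin{equation}\label{pi}
v(\pi\zeta)=q^2v(\zeta)\ \text{ if }v(\zeta)<\kappa q^{-2},\qquad v(\pi\zeta)\geq\kappa\ \text{ otherwise}.
\end{equation}
By induction, $m_L(t)=\kappa q^{\ord t}$ for $t\in V_i\setminus L$.

The lattice $\Lambda\subset\BV_i$ of Proposition \ref{shift} is $O_{E_i}$-stable and is not self-dual. For $u\in\Lambda^\vee\setminus\Lambda$ we have $m_L(u)=\kappa/q$. Then $m_L(\pi u)\geq\kappa>c$ by \eqref{pi}, so $\pi u\in\Lambda$. Thus $\Lambda=\pi\Lambda^\vee$, which forces $\ord u=-1$. This proves the claim on parities. By \eqref{pi} again, $m_L(u)=\kappa q^{\ord u}$ for all $u\in\BV_i$ with $\ord u<0$. Since $m_L(u)\neq m_L(t)$, we have $m_L(u-t)=\min(m_L(u),m_L(t))$, and the lemma follows.
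\end{proof}

\begin{proposition}\label{formula}
Let $x\in\CN^g(O_C)$ have type $\iota$ and Tate lattice $T$. Then $m_x(u)=e^{-1}h_T(u)$ whenever $u_i\neq0$.
\end{proposition}

\begin{proof}
Choose a sublattice $L\oplus L^i\subset T$, with $L^i\subset\BV^i$ and $L=\{\ord\geq r\}\subset V_i$ for some $r>\ord u_i$ of the parity of $V_i$. The corresponding group $X'$ is the product $Y'_L\times(L^i\otimes\CE)$. So for $y\in\BV_i\oplus V_i$ and $w\in\BV^i$ we have $m_{L\oplus L^i}(y+w)=m_L(y)\one_{L^i}(w)$. Since $\vol L=q^{-r}$, the relation \eqref{distribution} and Lemma \ref{maximal} give
\begin{equation}\label{integral}
m_T(u)=\kappa\int_{\{t\in V_i\mid t+u^i\in T\}}q^{\min(\ord u_i,\,\ord t)}\,dt.
\end{equation}
Write $V_{i,j}=\{\ord\geq j\}\subset V_i$, and expand $q^m=(1-q^{-1})\sum_{j\leq m}q^j$. Then \eqref{integral} becomes
\[
m_T(u)=\sum_{j\in\BZ}a_j\one_{L_j}(u),\qquad a_j=\frac{q^{j+1}\vol(T\cap V_{i,j})}{e(q+1)}>0,
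\]
where
\[
L_j=\{u\in\BV\mid\ord u_i\geq j,\ u^i\in T+V_{i,j}\}.
\]
The terms with $j\geq0$ add up to $e^{-1}h_T(u)$. The $L_j$ form a decreasing chain of lattices. So by Proposition \ref{shift}(a), it remains to show that the constant $c$ attached to $x$ equals $c_0=\sum_{j<0}a_j$.

The dual of $\BV^i\cap(T+V_{i,j})$ is the projection to $\BV^i$ of $T\cap(V_{i,-1-j}\oplus\BV^i)$, because $T$ is self-dual. Hence $L_j^\vee=L_{-1-j}$. In particular $L_0$ is integral, and so is the lattice $\Lambda$ of Proposition \ref{shift}. Their duals $L_{-1}$ and $\Lambda^\vee$ are not integral, since $\BV$ has no self-dual lattice. So there are vectors $u'\in L_{-1}\setminus\Lambda$ and $u''\in\Lambda^\vee\setminus L_0$, which we may take with nonzero $i$-th components. Proposition \ref{shift} now gives
\[
c\geq m_T(u')\geq c_0\geq m_T(u'')\geq c.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{horizontal}]
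Sum Proposition \ref{formula} over the lattices of Lemma \ref{points}, over the $e_if_i$ types belonging to $i$, and over the inert $i$.
\end{proof}

\begin{remark}
Let $E_i=F$ and $T\cap V_i=\{\ord\geq r\}$, and let $u\in\BV_i$ satisfy $0\leq\ord u<r$. Then $m_x(u)=(1+p+\dots+p^{\ord u})/(p^r+p^{r-1})$. For $n=2$ this is the known multiplicity for a quasi-canonical lifting of level $r$ (\cite{Gr}, \cite[\S8]{KR}).
\end{remark}

\section{The derived fixed point locus}\label{s:fix}

We keep $g\in\U(\BV)$ as above. Let $\CJ$ be the ideal of $\CN_\red$ in $\CN$.

\begin{lemma}\label{structure}
Let $\CR$ be the completed local ring of $\CN^g$ at a point of $\CN^g(k)$.
\begin{enumerate}
\item[(a)] The algebra $\CR[1/p]$ is finite \'etale over $\breve F$, and $\Gamma_g$ meets $\Delta$ transversally at its points.
\item[(b)] Every prime ideal of $\CR$ that contains $p$ contains $\CJ$.
\end{enumerate}
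\end{lemma}

\begin{proof}
A maximal ideal of $\CR[1/p]$ comes from a point $x\colon\CR\to O_K$. The tangent space of the generic fiber of $\CN$ at $x$ is $\Hom((\Fil X)_1,\CL)\otimes K$. The eigenvalues of $g$ on $\BD(X)_1\otimes K$ are distinct, so $g$ fixes no nonzero tangent vector. This proves transversality. It also shows that every localization of the noetherian ring $\CR[1/p]$ at a maximal ideal is a finite extension of $\breve F$. This proves (a).

Suppose that (b) fails. The punctured spectrum of $\CR/p$ is Jacobson, so there is a local homomorphism $\CR\to k[[t]]$ that does not kill $\CJ$. It gives a $p$-divisible group $X$ over $k[[t]]$ with an action of $R$. Evaluate its Dieudonn\'e crystal on $\bO[[t]]$, invert $p$, and decompose the result according to the field factors of $E$. Each summand is free over the principal ideal domain $\bO[[t]][1/p]$. The determinant of Frobenius on it is a unit of this ring, hence a power of $p$ times a unit of $\bO[[t]]$. So its average slope at the generic point is the same as at the closed point, namely $1/2$. Each summand is isoclinic at the geometric generic point, since it carries an action of a field whose degree equals its rank.

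Thus $X$ is isoclinic at both points. An isoclinic $p$-divisible group over $k[[t]]$ is isogenous to a constant one \cite[Th.\ 2.1 and \S3]{OZ}. By rigidity, the framing of $X$ then extends to a quasi-isogeny over $\Spec k[[t]]$. So our point comes from a morphism $\Spec k[[t]]\to\CN$. This morphism factors through $\CN_\red$, a contradiction.
\end{proof}

\begin{proposition}\label{decomposition}
There is a good function $\phi\in\CS(\BV)$ such that, for all cyclic $u$,
\[
\Int(g,u)=\Hor(u)+\sum_{\gamma\in\Gamma}\phi(\gamma u).
\]
In particular $\Int(g,\cdot)$ is locally constant.
\end{proposition}

\begin{proof}
The space underlying $\CN^g$ is covered by the varieties $\CV(\Lambda)$ with $g\Lambda=\Lambda$, so it is quasi-compact modulo $\Gamma$. The space underlying $\CN^g\cap\CZ(u)$ is covered by the finitely many of these with $\Lambda\supset Ru$. Moreover $m_x(u)<\infty$ for all $x\in\CN^g(O_C)$, by Proposition \ref{formula}. By Lemma \ref{structure}, $\CN^g\cap\CZ(u)$ is therefore a proper scheme on which $p$ is nilpotent. Hence $\CF\mapsto\chi(\CF\Ltimes\CO_{\CZ(u)})$ is an additive function on coherent sheaves on $\CN^g$. We evaluate it on the $\Gamma$-equivariant sheaves $\CT_r=\mathcal Tor_r(\CO_{\Gamma_g},\CO_\Delta)$.

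By Lemma \ref{structure}(a), $\CT_r$ is $p$-power torsion for $r>0$. The quotient of $\CT_0=\CO_{\CN^g}$ by its $p$-power torsion is the structure sheaf of a disjoint union of formal spectra of reduced finite flat $\bO$-algebras. On such an algebra, the colength of a local equation of $\CZ(u)$ is the sum of its valuations at the $O_C$-points. So this quotient contributes $\sum_xm_x(u)$, which is $\Hor(u)$ by Theorem \ref{horizontal}.

It remains to treat a $\Gamma$-equivariant $p$-power torsion sheaf $\CF$. By Lemma \ref{structure}(b) and quasi-compactness modulo $\Gamma$, it is killed by a power of $\CJ$. After filtering, we may assume that it is a sheaf on a reduced $\Gamma$-stable closed subscheme of $\CN^g$. The irreducible components $Y$ of this subscheme are projective and form finitely many $\Gamma$-orbits. The stabilizer of $Y$ in $\Gamma$ fixes the lattice $\bigcap_{s\in Y}\Lambda_s$, so it is trivial.

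By Proposition \ref{vertical}, the sheaf $\bigoplus_Y\CF|_Y$ thus contributes $\sum_\gamma\phi(\gamma u)$ for some good $\phi$. The kernel and cokernel of $\CF\to\bigoplus_Y\CF|_Y$ are equivariant and have supports of smaller dimension. We conclude by induction on this dimension.
\end{proof}

\part{Proof of the main theorems}

\section{The proof of FL and AFL}

\begin{theorem}[FL]\label{thm FL}
For every srs pair $(g,u)$ in any hermitian space, $P(g,u;-1)=N(g,u)$.
\end{theorem}

\begin{proof}
We use induction on $n$. We may assume that the characteristic polynomial of $g$ is integral, since otherwise both sides vanish. Consider the locally constant function $D=\varphi-N$ on $E_0^\times$.

The function $\varphi$ is modular by Proposition \ref{analytic}. On a $g$-space $V$ we have $N(g,u)=\sum_{\gamma\in\Gamma}\phi(\gamma u)$, where $\phi=\sum\one_T$ and $T$ runs over representatives for the $\Gamma$-orbits of $g$-stable self-dual lattices. This $\phi$ is good, so $N$ is modular by Lemma \ref{modular}(b). Hence $D$ is modular.

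The function $D$ vanishes unless $\CM(g,u)\neq\emptyset$. So it is supported on the lattice $R_0^*$, where $\tr\xi=\pair{u,u}$ lies in $\BZ_p$. It vanishes almost everywhere on $\{\tr\xi\in\BZ_p^\times\}$. For $n\geq2$ this follows from Proposition \ref{reduction} and the induction hypothesis. For $n=1$ it holds because $\CM(g,u)=\{O_Fu\}$. Lemma \ref{uncertainty} now gives $D=0$.
\end{proof}

\begin{theorem}[AFL]\label{thm AFL}
Conjecture \ref{AFL} holds over $\BQ_p$ for every odd prime $p$ and every $n$.
\end{theorem}

\begin{proof}
Since $\BV_n$ has no self-dual lattice, Theorem \ref{thm FL} gives $P(g,u;-1)=0$. By Lemma \ref{translate}, it remains to prove that $P'(g,u;-1)=\Int(g,u)$ for srs pairs. We use induction on $n$, and again we may assume that the characteristic polynomial of $g$ is integral. Consider the function
\[
D=\one_{\Omega_\BV}\varphi'-\Int(g,\cdot)=\bigl(\one_{\Omega_\BV}\varphi'-\Hor\bigr)-\bigl(\Int(g,\cdot)-\Hor\bigr).
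\]
The first term on the right is modular by Corollary \ref{derivative} and Theorem \ref{thm FL}. The second is $E^1$-invariant, so it is modular by Proposition \ref{decomposition} and Lemma \ref{modular}(b). Hence $D$ is modular. It is also locally constant on $E_0^\times$.

As before, $D$ is supported on $R_0^*$. It vanishes almost everywhere on $\{\tr\xi\in\BZ_p^\times\}$. For $n\geq2$ this follows from Proposition \ref{reduction} and the induction hypothesis. For $n=1$ it holds because $\BV_1$ has no vector of unit norm. By Lemma \ref{uncertainty}, $D=0$.
\end{proof}

\begin{thebibliography}{GGP}

\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. 170 (2021); arXiv:1901.02653.

\bibitem[CS]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

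\bibitem[CCO]{CCO} C.-L. Chai, B. Conrad and F. Oort, \emph{Complex multiplication and lifting problems}, Math. Surveys Monogr. 195, Amer. Math. Soc., 2014.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

\bibitem[Gr]{Gr} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986).

\bibitem[GZ]{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem[Ho12]{Ho12} B. Howard, \emph{Complex multiplication cycles and Kudla--Rapoport divisors}, Ann. of Math. 176 (2012).

\bibitem[Ho19]{Ho19} B. Howard, \emph{Linear invariance of intersections on unitary Rapoport--Zink spaces}, Forum Math. 31 (2019); arXiv:1811.01482.

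\bibitem[KR]{KR} S. Kudla and M. Rapoport, \emph{Special cycles on unitary Shimura varieties I. Unramified local theory}, Invent. Math. 184 (2011).

\bibitem[LZ]{LZ} C. Li and W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022); arXiv:1908.01701.

\bibitem[Li]{Li} Q. Li, \emph{An intersection formula for CM cycles on Lubin--Tate spaces}, Duke Math. J. 171 (2022).

\bibitem[Me]{Me} W. Messing, \emph{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Mi]{Mi} A. Mihatsch, \emph{Relative unitary RZ-spaces and the arithmetic fundamental lemma}, J. Inst. Math. Jussieu 21 (2022); arXiv:1611.06520.

\bibitem[MZ]{MZ} A. Mihatsch and W. Zhang, \emph{On the Arithmetic Fundamental Lemma conjecture over a general $p$-adic field}, arXiv:2104.02779.

\bibitem[OZ]{OZ} F. Oort and Th. Zink, \emph{Families of $p$-divisible groups with constant Newton polygon}, Doc. Math. 7 (2002).

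\bibitem[RTZ]{RTZ} M. Rapoport, U. Terstiege and W. Zhang, \emph{On the arithmetic fundamental lemma in the minuscule case}, Compos. Math. 149 (2013).

\bibitem[Ra]{Ra} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem[SW]{SW} P. Scholze and J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).

\bibitem[VW]{VW} I. Vollaard and T. Wedhorn, \emph{The supersingular locus of the Shimura variety of $\mathrm{GU}(1,n-1)$ II}, Invent. Math. 184 (2011).

\bibitem[We]{We} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).

\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, Princeton Univ. Press, 2013.

\bibitem[Y]{Y} Z. Yun, \emph{The fundamental lemma of Jacquet and Rallis}, with an appendix by J. Gordon, Duke Math. J. 156 (2011).

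\bibitem[Z12]{Z12} W. Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. 188 (2012).

\bibitem[Z21]{Z21} W. Zhang, \emph{Weil representation and Arithmetic Fundamental Lemma}, Ann. of Math. 193 (2021); arXiv:1909.02697.

\bibitem[ZZ]{ZZ} Z. Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, arXiv:2112.11994.

\end{thebibliography}

\end{document}
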